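# From Hyperbolic to Siegel Parameters along Internal Rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Julia set of $f_c(z)=z^2+c$ moves holomorphically while $c$ stays in a hyperbolic component of the Mandelbrot set. We prove that this motion converges uniformly as $c$ tends radially to a boundary parameter $\hat c$ if and only if the Julia set of $f_{\hat c}$ is locally connected. No condition is imposed on the component or on the internal angle. In particular, the motion lands along almost every internal ray, including every ray of bounded type. For irrational angles we also determine all sequences of parameters in the component along which it converges uniformly. As a by-product, Yoccoz's function has a non-tangential limit at every point of the unit circle.

## 1. Introduction and main results

**Hyperbolic components and internal rays.** Write $J(f_c)$ and $K(f_c)$ for the Julia set and the filled Julia set of $f_c(z)=z^2+c$. Fix a hyperbolic component $\mathbb X$ of the Mandelbrot set $\mathbb M$, and let $p$ be its period. The multiplier of the attracting cycle identifies $\mathbb X$ with the unit disk $\mathbb D$. The inverse identification extends to a homeomorphism $\Phi:\overline{\mathbb D}\to\overline{\mathbb X}$ [DH1, Mi1]. Put $\sigma=\Phi(0)$.

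The *internal ray* of angle $\theta$ is $\Phi([0,1)\hat\lambda)$, where $\hat\lambda=e^{2\pi i\theta}$. It ends at $\hat c=\Phi(\hat\lambda)$. We say that $c\to\hat c$ *radially* if $\Phi^{-1}(c)\to\hat\lambda$ non-tangentially. In [CK] this is called convergence along a thick internal ray.

**Holomorphic motion of the Julia sets.** There is a unique family of conjugacies
$$h_c:J(f_\sigma)\to J(f_c)\qquad(c\in\mathbb X)$$
such that $h_\sigma$ is the identity and $c\mapsto h_c(z)$ is holomorphic for each $z$ [Mc1, §4]. When $\theta$ is rational, Chen and Kawahira [CK] proved that $h_c$ converges uniformly, at a Hölder rate, as $c\to\hat c$ radially.

**Siegel and Cremer parameters.** When $\theta$ is irrational, the critical point of $f_{\hat c}$ is recurrent and lies in the Julia set. The limit map is not expanding near its postcritical set, and no local normal form describes the perturbation.

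The model family is $P_\lambda(z)=\lambda z+z^2$, with critical point $\omega_\lambda=-\lambda/2$. *Yoccoz's function* is the bounded holomorphic function
$$u(\lambda)=\lim_{n\to\infty}\lambda^{-n}P_\lambda^n(\omega_\lambda)\qquad(0<|\lambda|<1).$$
Put $r(\lambda)=|u(\lambda)|$ for $0<|\lambda|<1$. For $|\lambda|=1$, let $r(\lambda)$ be the conformal radius at $0$ of the Siegel disk $\Delta_\lambda$ of $P_\lambda$, or $0$ if there is none.

**Example.** In the main cardioid, $J(f_{\hat c})$ is locally connected when $\theta$ is the golden mean [Pe]. It is not locally connected if the indifferent fixed point is a Cremer point, or if it has a Siegel disk whose boundary misses the critical point [Mi2, §18].

**Main results.** Local connectivity of the limit is the only obstruction to uniform convergence of the motion.

**Theorem 1.1 (Main Theorem).** *For every hyperbolic component $\mathbb X$ and every $\hat c\in\partial\mathbb X$, the following are equivalent.*

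1. *$J(f_{\hat c})$ is locally connected.*
2. *$h_c$ converges uniformly as $c\to\hat c$ radially.*
3. *$h_{c_k}$ converges uniformly for some sequence $c_k\to\hat c$ in $\mathbb X$.*

*In this case the limit is a semiconjugacy from $J(f_\sigma)$ onto $J(f_{\hat c})$.*

**Corollary 1.2 (Almost Every Internal Ray).** *Suppose that $\theta=[0;a_1,a_2,\dots]$ satisfies $\log a_n=O(\sqrt n)$. Then in every hyperbolic component, $h_c$ converges uniformly as $c\to\hat c$ radially. This applies to almost every $\theta$ and to every $\theta$ of bounded type.*

For irrational angles we can treat an arbitrary approach from within $\mathbb X$.

**Theorem 1.3 (Strong Convergence).** *Let $\theta$ be irrational, and let $c_k=\Phi(\lambda_k)\in\mathbb X$ tend to $\hat c$. The following are equivalent.*

1. *$h_{c_k}$ converges uniformly.*
2. *$J(f_{\hat c})$ is locally connected and $J(f_{c_k})\to J(f_{\hat c})$ in the Hausdorff metric.*
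3. *$J(f_{\hat c})$ is locally connected and $r(\lambda_k)\to r(\hat\lambda)$.*

Yoccoz [Y] proved that $|u|$ has a non-tangential limit at every boundary point. Our method also controls the argument of $u$.

**Theorem 1.4 (Yoccoz's Function).** *The function $u$ has a non-tangential limit at every point of $\partial\mathbb D$.*

Without local connectivity, even pointwise convergence can fail.

**Theorem 1.5 (Non-landing).** *Let $\mathbb X$ be the main cardioid. For a residual set of angles $\theta$, there is a $z\in J(f_\sigma)$ such that $h_c(z)$ has no limit along the internal ray of angle $\theta$.*

**Remark 1.6.**

- The rational case of Theorem 1.1 is due to [CK] and, without a rate, to Kawahira [Ka]. See also McMullen [Mc2]. We know of no irrational angle for which uniform convergence had been proved.
- Theorem 1.3 is a polynomial counterpart of the theorem of Mj and Series [MS] that strong convergence of Kleinian surface groups implies uniform convergence of Cannon–Thurston maps.
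- The one a priori bound beyond the classical theory that we use is Theorem 8.1 below, due to Dudko and Lyubich [DL]. It concerns neutral maps of bounded type. We reach attracting maps through a Poisson integral in the multiplier, building on Yoccoz's use of $u$.
- Lemma E is a version of the real bounds and of Yoccoz's lemma for critical circle maps (see [dFdM]). Dudko and Lim [DLi] also derive real bounds in this setting. The star-like structure of hedgehogs described in [DL] is a qualitative relative of Lemma D. The paths of Lemma C follow the drop chains of [Pe, YZ]. Theorem 1.5 adapts Sørensen's construction [Sø] of non-landing external rays.
- We obtain no rate of convergence at irrational angles. Nor do we decide for which $\theta$ the Julia set is locally connected.

**Structure of the paper.** Section 2 fixes notation and states the known results we need. Section 3 deduces the main theorem from Lemmas A, B and C, which are proved in Sections 4, 5 and 6. Lemma A depends on Lemma D, a uniform continuity estimate for linearizing coordinates. Section 7 derives Lemma D from Lemma E, an estimate of harmonic measure that is proved in Section 8. Section 9 contains the proofs of the remaining statements.

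## 2. Linearizing maps and cluster sets

**Notation.** We write $e(t)=e^{2\pi it}$ and $\mathbb D_\rho=\{|z|<\rho\}$. For irrational $\theta=[0;a_1,a_2,\dots]$ with convergents $p_n/q_n$, put $\ell_n=|q_n\theta-p_n|$ and $\ell_{-1}=1$. Then
$$\ell_{n-1}=a_{n+1}\ell_n+\ell_{n+1},\qquad \ell_n<1/q_{n+1}.$$
The Brjuno function is $B(\theta)=\sum_{n\ge0}\ell_{n-1}\log(\ell_{n-1}/\ell_n)$.

**Böttcher maps.** For $c\in\mathbb M$, let $\phi_c:\mathbb C\setminus\overline{\mathbb D}\to\mathbb C\setminus K(f_c)$ be the inverse Böttcher map. It depends continuously on $c$. It extends continuously to the unit circle exactly when $J(f_c)$ is locally connected, and we then put $\gamma_c(t)=\phi_c(e(t))$. For $c\in\mathbb X$,
$$\gamma_c=h_c\circ\gamma_\sigma, \tag{2.1}$$
because both sides are continuous in $t$ and agree at periodic angles.

**Linearizing maps.** For $0<|\lambda|<1$, let $\kappa_\lambda=\lim\lambda^{-n}P_\lambda^n$ be the Koenigs function. The germ $\psi_\lambda(\zeta)=\kappa_\lambda^{-1}(u(\lambda)\zeta)$ is univalent on $\mathbb D$. It extends to an embedding $\overline{\mathbb D}\to K(P_\lambda)\subset\overline{\mathbb D_2}$ [Mi2, §8], and
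$$P_\lambda\circ\psi_\lambda(\zeta)=\psi_\lambda(\lambda\zeta),\qquad\psi_\lambda(1)=\omega_\lambda,\qquad\psi_\lambda'(0)=u(\lambda). \tag{2.2}$$
It is holomorphic in $\lambda$, with a removable singularity at $\lambda=0$.

A locally uniform limit of linearizing maps is constant or is again a linearizing map. Hence $r$ is upper semicontinuous at each point of $\partial\mathbb D$. We use the following three theorems.

**Theorem 2.1 (Yoccoz [Y]).** *For every $\hat\lambda\in\partial\mathbb D$, $r(\lambda)\to r(\hat\lambda)$ as $\lambda\to\hat\lambda$ non-tangentially. For irrational $\theta$, $r(e(\theta))>0$ if and only if $B(\theta)<\infty$.*

**Theorem 2.2 (Buff–Chéritat [BC]).** *The function $B(\theta)+\log r(e(\theta))$, defined where $B(\theta)<\infty$, extends continuously to $\mathbb R/\mathbb Z$.*

If $B(\theta)<\infty$, the bounded type numbers $\theta^{(n)}=[0;a_1,\dots,a_n,1,1,\dots]$ satisfy $B(\theta^{(n)})\to B(\theta)$ by dominated convergence. Therefore
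$$r(e(\theta^{(n)}))\to r(e(\theta)). \tag{2.3}$$

**Theorem 2.3 (Petersen–Zakeri [PZ]).** *The set $\mathcal E=\{e(\theta):\log a_n=O(\sqrt n)\}$ has full measure in $\partial\mathbb D$. For $\mu\in\mathcal E$, the set $J(P_\mu)$ is locally connected, and $\Delta_\mu$ is a Jordan domain with $\omega_\mu\in\partial\Delta_\mu$.*

For $\mu\in\mathcal E$, let $\psi_\mu:\overline{\mathbb D}\to\overline{\Delta_\mu}$ be the Riemann map with $\psi_\mu(0)=0$ and $\psi_\mu(1)=\omega_\mu$. When the rotation number is of bounded type, $\partial\Delta_\mu$ is a quasicircle [D].

**Locally connected Julia sets.** Let $f$ be a quadratic polynomial with an irrationally indifferent cycle of period $p$. Suppose that $J=J(f)$ is locally connected, and put $K=K(f)$. The following facts are standard.

**(L1)** The cycle is linearizable, the bounded Fatou components are Jordan domains, and one Siegel disk $U$ has the critical point on its boundary [Mi2, §18].

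It follows that $f^p|_{\overline U}$ is conjugate to an irrational rotation of $\overline{\mathbb D}$. The critical orbit under $f^p$ is dense in $\partial U$, so $U$ is unique. The closure of each bounded Fatou component is mapped homeomorphically onto $\overline U$ by an iterate. All periodic points in $J$ are repelling, and no eventually periodic point is precritical.

**(L2)** Any two points $x,y\in K$ are joined by a unique *regulated arc* $[x,y]\subset K$, which crosses bounded Fatou components along radii. Any three points span a tripod, possibly degenerate. An interior point of $[x,y]$ that lies in $J$ separates $x$ from $y$ in $K$ [DH1, Exposé II; Z].

**(L3)** Different components of $K\setminus\{b\}$ are separated by pairs of external rays landing at $b$ [Mc1, §6]. If at least three rays land at $b$, then $b$ is eventually periodic or precritical [T]. If $p=1$, every point at which two rays land is precritical [Z].

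**(L4)** Every subcontinuum of $J$ is locally connected [Ku, §§51, 61].

**Straightening.** The next statement follows from the existence of the small copy of $\mathbb M$ with main component $\mathbb X$ [Mi1] and from the compactness of straightening maps [DH2, Ch. II]. For $p=1$ the maps in it are affine.

**Proposition 2.4.** *Let $\theta$ be irrational, and let $c_k=\Phi(\lambda_k)\in\mathbb X$ tend to $\hat c$. After passing to a subsequence, there are embeddings $\chi_k\to\chi$, converging uniformly on a neighborhood of $K(P_{\hat\lambda})$, with the following properties. The map $\chi_k$ conjugates $P_{\lambda_k}$ to $f_{c_k}^p$ near $K(P_{\lambda_k})$. It sends $\omega_{\lambda_k}$ to $0$, $K(P_{\lambda_k})$ into $K(f_{c_k})$, and $J(P_{\lambda_k})$ into $J(f_{c_k})$. The same holds for $\chi$, $P_{\hat\lambda}$ and $f_{\hat c}^p$.*

**Cluster sets.** Let $E$ be either $\overline{\mathbb D}$ or $\{1\le|w|\le2\}$. Let $g_k,g:E\to\mathbb C$ be continuous and uniformly bounded, with $g_k\to g$ locally uniformly on $E\setminus\partial\mathbb D$. The *cluster set* at $\zeta\in\partial\mathbb D$ consists of all limits of $g_{k_j}(\zeta_j)$ with $k_j\to\infty$ and $\zeta_j\to\zeta$. It equals
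$$\bigcap_{\epsilon>0}\ \limsup_{k\to\infty}\ g_k\big(E\cap\{|w-\zeta|<\epsilon\}\big).$$
Each upper limit here is a continuum, since the sets are connected and their lower limit is nonempty. So the cluster set is a continuum containing $g(\zeta)$. By compactness, $g_k\to g$ uniformly on $E$ if and only if all cluster sets are single points.

## 3. Proof of the main theorem assuming three lemmas

The essential implication is the following.

**Proposition 3.1.** *Let $\theta$ be irrational and let $J(f_{\hat c})$ be locally connected. If $c_k=\Phi(\lambda_k)\in\mathbb X$ tends to $\hat c$ and $r(\lambda_k)\to r(\hat\lambda)$, then $\gamma_{c_k}\to\gamma_{\hat c}$ uniformly.*

It rests on three lemmas, whose proofs are postponed.

**Lemma A (Linearizing Maps Converge).** *Let $|\hat\lambda|=1$ and $r(\hat\lambda)>0$. There is a conformal isomorphism $\hat\psi:\mathbb D\to\Delta_{\hat\lambda}$ fixing $0$ with the following property. If $\lambda_k\to\hat\lambda$ in $\mathbb D$ and $r(\lambda_k)\to r(\hat\lambda)$, then $\psi_{\lambda_k}\to\hat\psi$ locally uniformly on $\mathbb D$.*

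*If $J(P_{\hat\lambda})$ is locally connected, then $\hat\psi(1)=\omega_{\hat\lambda}$ and the convergence is uniform on $\overline{\mathbb D}$.*

**Lemma B (Subcontinua).** *Let $f,K,J,U$ be as in (L1), and let $Y\subset K$ be a continuum with more than one point. Then at least one of the following holds.*

*(a) Some $f^n(Y)$ contains two distinct points of $\overline U$.*

*(b) There are $x,y\in Y$ and infinitely many eventually periodic points of $J$, each separating $x$ from $y$ in $K$.*

**Stable paths.** Assume the hypotheses of Proposition 3.1. It suffices to prove convergence along a subsequence of any given subsequence, so we may use Proposition 2.4. Write $f,K,J,\phi,\gamma$ for the objects at $\hat c$, and $f_k,K_k,\phi_k,\gamma_k$ for those at $c_k$. Put $F=f^p$ and $F_k=f_k^p$.

By (L4), $J(P_{\hat\lambda})$ is locally connected. Hence Lemma A gives
$$\tau_k:=\chi_k\circ\psi_{\lambda_k}\longrightarrow\tau:=\chi\circ\hat\psi\quad\text{uniformly on }\overline{\mathbb D}. \tag{3.1}$$
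Here $\tau_k(\overline{\mathbb D})\subset K_k$ and $\tau_k(1)=0$. The map $\tau$ is a homeomorphism onto $\overline U$, and $F\circ\tau(\zeta)=\tau(\hat\lambda\zeta)$. Let $\alpha=\tau(0)$.

Every eventually periodic point $b$ of $f$ has a continuation $b_k\to b$ for $f_k$. If $b=\gamma(s)$, then $b$ is eventually repelling and is not precritical. In that case $\gamma_k(s)=b_k$ for large $k$, and $\phi_k\to\phi$ uniformly on the segment $[1,2]e(s)$ [DH1, Exposé VIII].

A path in $K$ joining eventually periodic points $a$ and $b$ is called *stable* if it is a uniform limit of paths in $K_k$ joining $a_k$ to $b_k$.

**Lemma C (Stable Paths Cross the Siegel Disk).** *There are distinct eventually periodic points $\beta^0,\beta^1,\ldots\in J$ and stable paths $\Sigma^j$ from $\alpha$ to $\beta^j$ with the following property. The path $\Sigma^j$ first traverses the radius $\tau([0,1]\hat\lambda^{-j})$, and afterwards stays outside $\overline U$.*

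**Proof of Proposition 3.1 assuming Lemmas A, B and C.** Let $Y(t)$ be the cluster set of the sequence $\phi_k$ at $e(t)$. We must show that each $Y(t)$ is a point. Clearly $f(Y(t))\subset Y(2t)$. Also $Y(t)\subset K$, because the Green function is jointly continuous in the parameter and the point.

*Step 1: $Y(t)\subset J$.* By (3.1) and a degree argument, each compact subset of $U$ lies in $\tau_k(\mathbb D)\subset K_k$ for large $k$. A small closed disk around an interior point of $K$ is mapped into $U$ by an iterate of $f$. So this disk lies in $K_k$ for large $k$, and its center does not belong to $Y(t)$.

*Step 2: Barriers.* Let $\Gamma$ be a stable path, possibly constant, from $\gamma(s)$ to $\gamma(s')$, where $s\ne s'$. Close it up with the two external rays, truncated at $|w|=2$, and an arc of the equipotential $|w|=2$. The resulting loop $\hat\Gamma$ is the uniform limit of loops $\hat\Gamma_k$ formed in the same way for $f_k$. We claim:
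$$\text{if }t\ne s,s',\text{ the winding number of }\hat\Gamma\text{ is constant on }Y(t)\setminus\hat\Gamma. \tag{3.2}$$

Let $Q$ be the part of a small disk centered at $e(t)$ that lies outside $\overline{\mathbb D}$, and fix $w_0\in Q$. The connected set $\phi_k(Q)$ misses $\hat\Gamma_k$. Any $z\in Y(t)\setminus\hat\Gamma$ is a limit of points $\phi_{k_j}(w_j)$ with $w_j\in Q$. For large $j$,
$$\operatorname{ind}(\hat\Gamma,z)=\operatorname{ind}(\hat\Gamma_{k_j},\phi_{k_j}(w_j))=\operatorname{ind}(\hat\Gamma_{k_j},\phi_{k_j}(w_0))=\operatorname{ind}(\hat\Gamma,\phi(w_0)).$$
This proves (3.2).

*Step 3: Conclusion.* Suppose that some $Y(t)$ is not a point, and apply Lemma B to it.

In case (b), choose a separating point $b\neq\gamma(t)$. By (L3), two rays landing at $b$ separate $x$ from $y$. Their angles differ from $t$. This contradicts (3.2) for the constant path at $b$.

In case (a), replace $t$ by $2^nt$. By Step 1, $Y(t)$ then contains distinct points $x,y\in\partial U$. The points $\tau(\hat\lambda^{-j})$ are dense in $\partial U$. So we can choose $i,j$ such that $\tau(\hat\lambda^{-i})$ and $\tau(\hat\lambda^{-j})$ separate $x$ from $y$ in $\partial U$, and such that $\beta^i,\beta^j\neq\gamma(t)$.

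Let $\Gamma$ be the reverse of $\Sigma^i$ followed by $\Sigma^j$. The loop $\hat\Gamma$ meets $\overline U$ in a single crosscut, which it traverses once. The points $x$ and $y$ lie on opposite sides of this crosscut, so their winding numbers differ by one. This again contradicts (3.2). ∎

**Proof of the main theorem.** Suppose that (1) holds. If $\theta$ is rational, (2) is [CK, Theorem 1.3]. If $\theta$ is irrational, (2) follows from Theorem 2.1, Proposition 3.1 and (2.1). Clearly (2) implies (3).

Suppose that (3) holds. By (2.1), the sequence $\gamma_{c_k}$ is uniformly Cauchy. By the maximum principle, $\phi_{c_k}$ is uniformly Cauchy on $|w|\ge1$. Its limit is a continuous extension of $\phi_{\hat c}$, which gives (1).

The limit $h$ of $h_{c_k}$ satisfies $h\circ\gamma_\sigma=\gamma_{\hat c}$. So $h$ is a semiconjugacy onto $J(f_{\hat c})$. ∎

## 4. Proof of Lemma A assuming Lemmas B and D

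The next lemma gives a uniform modulus of continuity for the *inverses* of the linearizing maps.

**Lemma D.** *For every $r_0>0$ there is a constant $C$ with the following property. If $|\mu|=1$, $r(\mu)\ge r_0$, and $\psi:\mathbb D\to\Delta_\mu$ is a conformal isomorphism fixing $0$, then for all $\zeta,\zeta'\in\mathbb D$,*
$$|\zeta-\zeta'|\le\eta\big(|\psi(\zeta)-\psi(\zeta')|\big),\qquad\text{where }\ \eta(s)=\frac{C}{\sqrt{\log(5/s)}},\quad\eta(0)=0.$$

**Approximation by neutral parameters.** We first prove Lemma A with $\lambda_k$ replaced by a sequence $\mu_k\in\mathcal E$ such that $\mu_k\to\hat\lambda$ and $r(\mu_k)\to r(\hat\lambda)$. Such sequences exist by (2.3). Lemma D applies to $\psi_{\mu_k}$ with a common $\eta$, and by continuity it holds on $\overline{\mathbb D}$. Write $P=P_{\hat\lambda}$, $\Delta=\Delta_{\hat\lambda}$ and $\omega=\omega_{\hat\lambda}$.

Any subsequential limit $\psi$ of $\psi_{\mu_k}$ is a linearizing map with $|\psi'(0)|=r(\hat\lambda)$. It is therefore an isomorphism onto $\Delta$. Since $\psi_{\mu_k}(\mu_k^n)=P_{\mu_k}^n(\omega_{\mu_k})$, Lemma D gives
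$$|\hat\lambda^n-\zeta|\le\eta\big(|P^n(\omega)-\psi(\zeta)|\big)\qquad(n\ge0,\ \zeta\in\mathbb D). \tag{4.1}$$

Let $\psi(e^{i\vartheta}\,\cdot)$ be another such limit, possibly from another sequence. The boundary $\partial\Delta$ lies in the closure of the critical orbit. So we can choose $n$ and $\zeta$ for which the right side of (4.1) is arbitrarily small. Both $\zeta$ and $e^{-i\vartheta}\zeta$ are then arbitrarily close to $\hat\lambda^n$, which forces $e^{i\vartheta}=1$. Thus the limit is unique, and we call it $\hat\psi$.

Now suppose that $J(P)$ is locally connected. Then $\hat\psi$ extends to a homeomorphism $\overline{\mathbb D}\to\overline\Delta$. Let $Y_\zeta\subset K(P)$ be the cluster set of $\psi_{\mu_k}$ at $\zeta\in\partial\mathbb D$. Lemma D gives
$$|\zeta-\zeta'|\le\eta(|z-\hat\psi(\zeta')|)\qquad(z\in Y_\zeta),$$
first for $\zeta'\in\mathbb D$ and then for $\zeta'\in\overline{\mathbb D}$. Hence
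$$Y_\zeta\cap\overline\Delta=\{\hat\psi(\zeta)\}. \tag{4.2}$$
Since $\omega\in Y_1\cap\overline\Delta$, we get $\hat\psi(1)=\omega$.

We have $P^n(Y_\zeta)\subset Y_{\hat\lambda^n\zeta}$. So (4.2) excludes case (a) of Lemma B for $Y_\zeta$. Case (b) is excluded by the last assertion of (L3). Each $Y_\zeta$ is therefore a point, and $\psi_{\mu_k}\to\hat\psi$ uniformly on $\overline{\mathbb D}$.

**A Poisson formula.** Let $\nu_\lambda$ be the harmonic measure on $\partial\mathbb D$ seen from $\lambda\in\mathbb D$. We claim that
$$\psi_\lambda(\zeta)=\int\psi_\mu(\zeta)\,d\nu_\lambda(\mu)\qquad(\zeta\in\overline{\mathbb D}). \tag{4.3}$$

For almost every $\mu\in\mathcal E$, the function $u$ has a non-tangential limit $u^*(\mu)$. By Theorem 2.1, $|u^*(\mu)|=r(\mu)$. As $\lambda\to\mu$ non-tangentially, $\psi_\lambda$ converges locally uniformly to the linearizing map $\psi_\mu^*$ with derivative $u^*(\mu)$ at $0$. This map is onto $\Delta_\mu$, so it is continuous on $\overline{\mathbb D}$.

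The function $\lambda\mapsto\psi_\lambda(\zeta)$ is bounded and holomorphic. Hence (4.3) holds with $\psi_\mu^*$ in place of $\psi_\mu$, first for $|\zeta|<1$ and then, by dominated convergence, for $|\zeta|=1$. At $\zeta=1$ it reads
$$-\lambda/2=\int\psi_\mu^*(1)\,d\nu_\lambda(\mu).$$
By uniqueness of Poisson integrals, $\psi^*_\mu(1)=-\mu/2$ almost everywhere. So $\psi^*_\mu=\psi_\mu$ almost everywhere, which proves (4.3).

**Approximation by attracting parameters.** Let $\lambda_k$ be as in Lemma A. The measures $\nu_{\lambda_k}$ concentrate at $\hat\lambda$. The function $r$ is bounded and is upper semicontinuous at $\hat\lambda$. Moreover,
$$\int r\,d\nu_{\lambda_k}\ge|u(\lambda_k)|\longrightarrow r(\hat\lambda).$$
These facts imply
$$\int\big(|\mu-\hat\lambda|+|r(\mu)-r(\hat\lambda)|\big)\,d\nu_{\lambda_k}(\mu)\longrightarrow0. \tag{4.4}$$

Let $\|\cdot\|$ be the supremum norm on a compact subset of $\mathbb D$, or on $\overline{\mathbb D}$ in the locally connected case. By the first part of the proof, $\|\psi_\mu-\hat\psi\|$ is small whenever $\mu\in\mathcal E$ and the integrand in (4.4) is small. It is always at most $4$. Hence
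$$\|\psi_{\lambda_k}-\hat\psi\|\le\int\|\psi_\mu-\hat\psi\|\,d\nu_{\lambda_k}(\mu)\longrightarrow0.\qquad∎$$

## 5. Proof of Lemma B

Suppose that (a) fails. By (L1), $Y$ meets the closure of each bounded Fatou component in at most one point. In particular $Y\subset J$.

Choose distinct $x,y\in Y$. By (L2), every point of $[x,y]\cap J$ belongs to $Y$. If $[x,y]$ entered a Fatou component, it would contain two points of its boundary, both in $Y$. Hence $[x,y]\subset Y\subset J$.

Let $[z',z'']$ be a nondegenerate subarc of the interior of $[x,y]$. We show that it contains an eventually periodic or precritical point.

The component of $K\setminus\{z',z''\}$ containing the open subarc is open in $K$ and meets $J$. So it contains a periodic point $a\in J$. Let $b$ be the center of the tripod spanned by $x,y,a$. Then $b\in[z',z'']$, since otherwise $z'$ or $z''$ would separate $a$ from the open subarc.

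If $b=a$, we are done. Otherwise, by (L2), the points $x,y,a$ lie in three different components of $K\setminus\{b\}$. By (L3), $b$ is then eventually periodic or precritical.

So the interior of $[x,y]$ contains infinitely many eventually periodic points or infinitely many precritical points. In the first case (b) holds.

In the second case, let $\omega$ be the critical point. There are $z_1,z_2\in Y$ and $n_1<n_2$ with
$$f^{n_1}(z_1)=f^{n_2}(z_2)=\omega,\qquad n_1\equiv n_2\pmod p.$$
Then $f^{n_2}(Y)$ contains the two distinct points $\omega$ and $f^{n_2-n_1}(\omega)$ of $\partial U$. This contradicts the failure of (a). ∎

## 6. Proof of Lemma C

We use the notation of Section 3. Since $F$ is even and is injective on $\overline U$, we have $\overline U\cap(-\overline U)=\{0\}$.

**A path to a repelling point.** Let $A_0$ be the arc that follows $\tau([0,1])$ from $\alpha$ to $0$, and then $-\tau([0,1])$ from $0$ to $-\alpha$. It meets $J$ only at $0$. The critical values of the iterates of $F$ lie in $J\setminus\{0\}$, so $A_0$ avoids them.

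Since $F(-\alpha)=\alpha$, we can define $A_{n+1}$ inductively as the lift of $A_n$ under $F$ that starts at the endpoint of $A_n$.

The first half of $A_1$ is $-\tau([0,1]\hat\lambda^{-1})$, and $F$ maps the rest into $-U$. Hence $A_1$ misses $\overline U$. By invariance of $\overline U$, so does every $A_n$ with $n\ge1$.

The only point of $A_1\cap J$ is $z_1=-\tau(\hat\lambda^{-1})$, and $F(z_1)=0$. If $z_1$ lay on the boundary of another Siegel disk, so would $0$, contrary to (L1). Thus $A_1$ misses the postcritical set.

Choose a bounded simply connected neighborhood of $A_1$ that also misses the postcritical set. The inverse branches of the iterates of $F$ form a normal family on it. All their limits are constant, because the neighborhood meets $J$. Hence $\operatorname{diam}A_n\to0$.

Every accumulation point of the concatenation $A_0A_1A_2\cdots$ is therefore fixed by $F$. The accumulation set is connected, so it is a single fixed point $\beta$. Each $A_n$ meets $J$, so $\beta\in J$. Thus $\beta$ is repelling and lies outside $\overline U$. Let $\Sigma^0$ be the concatenation, completed by $\beta$.

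**Stability.** Define $A_{0,k}\subset K_k$ in the same way from $\tau_k$. By (3.1), $A_{0,k}\to A_0$ uniformly. For each fixed $n$, the successive lifts $A_{n,k}$ under $F_k$ exist for large $k$ and converge uniformly to $A_n$.

Choose a small disk around $\beta$ on which $F$ and $F_k$ are injective, and which their local inverses $G$ and $G_k$ map into itself with a common contraction factor. Fix $n$ so large that all $A_m$ with $m\ge n$ lie in this disk. Then $A_{n+i}=G^i(A_n)$.

Continue the path $A_{0,k}\cdots A_{n,k}$ by the arcs $G_k^i(A_{n,k})$, $i\ge1$. This gives a path in $K_k$ from $\alpha_k$ to $\beta_k$, and these paths converge uniformly to $\Sigma^0$. So $\Sigma^0$ is stable.

**Pulling back.** The path $\Sigma^0$ avoids the critical values of all iterates of $F$. Let $\Sigma^j$ be its lift under $F^j$ starting at $\alpha$, and let $\beta^j$ be the endpoint. Lifting the approximating paths shows that $\Sigma^j$ is stable. It begins with $\tau([0,1]\hat\lambda^{-j})$. The remainder misses $\overline U$, because its image under $F^j$ does.

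The lift of $\Sigma^0$ under $F$ that ends at $\beta$ is $A_1A_2\cdots$, which starts at $-\alpha$. Hence $\beta^1\neq\beta$. Since $F(\beta^{j+1})=\beta^j$, the point $\beta^j$ has preperiod exactly $j$. So the points $\beta^j$ are distinct. ∎

## 7. Proof of Lemma D assuming Lemma E

By (2.3) and passage to a limit of linearizing maps, it suffices to treat $\mu=e(\theta)$ with $\theta$ of bounded type. The inequality is invariant under rotation, so we may take $\psi=\psi_\mu$. By Theorem 2.2, $B(\theta)\le M$ for some $M=M(r_0)$.

In this section and the next, $C$ denotes constants that depend only on $M$, and $\asymp$ means comparability up to such a constant. Note that $\ell_n\ge\ell_{n-1}e^{-M/\ell_{n-1}}$. In particular $\ell_4\ge1/C$.

**Harmonic measure from infinity.** Put $P=P_\mu$, $\Delta=\Delta_\mu$ and $\Omega=\mathbb C\setminus\overline\Delta$. Let $\Psi:\mathbb C\setminus\mathbb D\to\overline\Omega$ be an exterior Riemann map. Choose an increasing homeomorphism $x:\mathbb R\to\mathbb R$ with
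$$\Psi(e(x(\xi)))=\psi(e(\xi)).$$
For an interval $I$ of length less than one, let $m(I)$ be the length of $x(I)$. This is the harmonic measure of $\psi(e(I))$ in $\Omega$, seen from infinity. Put
$$m_n=\min\{m(I):|I|=\ell_n\}.$$

**Lemma E.** *We have $m_4\ge1/C$, and $m_n\ge m_{n-1}/(Ca_{n+1}^2)$ for $n\ge5$.*

**An energy estimate.** Let $H=x^{-1}$, and put $\varrho(s)=\max_y\,(H(y+s)-H(y))$. Then $\varrho(s)\le\ell_n$ for $s\le m_n$. By Lemma E,
$$\int_0^{1/2}\varrho(s)\frac{ds}s\le\log\frac1{m_4}+\sum_{n\ge5}\ell_{n-1}\log\frac{m_{n-1}}{m_n}\le C+C\sum_{n\ge5}\ell_{n-1}(1+\log a_{n+1})\le C.$$
The last inequality uses $B(\theta)\le M$.

Let $W$ be the harmonic extension to $\overline{\mathbb D}$ of the circle homeomorphism $\psi^{-1}\circ\Psi$. By the Radó–Kneser–Choquet theorem, $W$ is a homeomorphism of $\overline{\mathbb D}$. We have $\int_0^1(H(y+s)-H(y))\,dy=s$. So Douglas's formula for the Dirichlet integral gives
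$$\int_{\mathbb D}|\nabla W|^2\le C\int_0^{1/2}\!\!\int_0^1\frac{(H(y+s)-H(y))^2}{s^2}\,dy\,ds\le C\int_0^{1/2}\varrho(s)\frac{ds}{s}\le C.$$
(For related energy criteria, see [AIMO].)

Define a homeomorphism $\Xi$ of the sphere by
$$\Xi=\psi^{-1}\ \text{ on }\overline\Delta,\qquad\Xi(\Psi(w))=1\big/\,\overline{W(1/\bar w)}\ \text{ for }|w|\ge1.$$
Use the spherical metric in the target. By conformal invariance, the Dirichlet integral of $\Xi$ on each side of $\partial\Delta$ is at most $C$. A quasicircle is removable for continuous $W^{1,2}$ maps, as one sees by straightening it quasiconformally. So $\Xi\in W^{1,2}$, with total energy at most $C$.

**The modulus of continuity.** Let $z,z'\in\Delta$, and suppose that $s=|z-z'|$ is small. By the Courant–Lebesgue lemma, some disk $D$ centered at $z$, with radius between $s$ and $\sqrt s$, satisfies
$$\operatorname{length}\Xi(\partial D)\le C/\sqrt{\log(1/s)}.$$

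The points $0,\ \omega_\mu,\ P(\omega_\mu)$ are at mutual distances at least $1/4$. So at least two of them lie outside $\overline D$. Their images under $\Xi$ are among $0,1,\mu$, which are at mutual distances at least $1/C$. Hence $\Xi(D)$ is the small component of the complement of $\Xi(\partial D)$, and
$$|\psi^{-1}(z)-\psi^{-1}(z')|\le C/\sqrt{\log(1/s)}.$$
For the remaining values $s\le4$, the inequality of Lemma D holds after enlarging $C$. ∎

## 8. Proof of Lemma E

We keep the notation of Section 7. An interval of length $\ell_n$ in the coordinate $\xi$ is said to have *level $n$*.

**Theorem 8.1 (Dudko–Lyubich [DL, Theorem 1.1]).** *There is an absolute constant $\mathbf K$ with the following property. Let $\theta$ be of bounded type. Let $I\subset\partial\Delta$ be an arc of level $n$, and let $3I$ be its union with the two adjacent arcs of level $n$. Then the family of curves in $\hat{\mathbb C}\setminus\overline\Delta$ joining $I$ to $\partial\Delta\setminus3I$ has extremal width at most $\mathbf K$.*

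**The first levels.** The preimage $P^{-1}(\psi(e(I+\theta)))$ consists of $\psi(e(I))$ and a symmetric arc. Seen from infinity in $P^{-1}(\Omega)$, each of the two has harmonic measure $m(I+\theta)/2$. Since $P^{-1}(\Omega)\subset\Omega$, we obtain $m(I+\theta)\le2m(I)$.

If $I$ has level $4$, its first $q_4+q_5$ rotates cover the circle. Hence $m_4\ge2^{-q_4-q_5}\ge1/C$.

**Neighboring intervals.** Let $I$ have level $n\ge4$. Since $\ell_n<1/8$, the complement of $3I$ contains an interval of level $4$. It therefore has harmonic measure at least $1/C$.

Suppose that an adjacent interval $I'$ of level $n$ had $m(I')$ much smaller than $m(I)$. Then $m(I')$ would also be much smaller than the harmonic measure of the complement of $3I$. In the coordinate given by $\Psi$, concentric circular arcs around $I'$ would form a family too wide for Theorem 8.1. Hence $m(I')\asymp m(I)$.

Covering by boundedly many adjacent intervals gives two consequences for $n\ge4$:
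$$m(I)\asymp m(I')\quad\text{if }\ell_n\le|I|,|I'|\le2\ell_n\text{ and }\operatorname{dist}(I,I')\le\ell_n, \tag{8.1}$$
$$m(I\pm\ell_n)\asymp m(I)\quad\text{if }\ell_n\le|I|<1. \tag{8.2}$$

**Inverse branches.** Fix $n\ge5$, and put $q=q_n$. The critical values of $P^q$ correspond to the points $\xi\in j\theta+\mathbb Z$ with $1\le j\le q$. These points divide $\mathbb R$ into intervals of length $\ell_{n-1}$ or $\ell_{n-1}+\ell_n$. We call the images of these open intervals under $x$ the *gaps*. Every gap has length at least $m_{n-1}$. By (8.1) at level $n-1$, adjacent gaps have comparable lengths.

Let $\mathbb H$ be the lower half-plane, and let $\Pi(w)=\Psi(e(w))$ be the universal covering $\mathbb H\to\Omega$. The map $P^q:P^{-q}(\Omega)\to\Omega$ is a covering, and $P^{-q}(\Omega)\subset\Omega$.

For each gap $T$, the local inverse of $P^q$ along $\partial\Delta$ therefore lifts to a holomorphic map $G_T:\mathbb H\to\mathbb H$ with $P^q\circ\Pi\circ G_T=\Pi$. Its boundary values on $T$ are
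$$G_T(x(\xi))=x\big(\xi-(q_n\theta-p_n)\big). \tag{8.3}$$
By reflection, $G_T$ extends to $(\mathbb C\setminus\mathbb R)\cup T$. If $G_T(w)=G_T(w')$, then $w-w'\in\mathbb Z$. So $G_T$ is injective on subsets of diameter less than one.

Let $T^-$ and $T^+$ be adjacent gaps, with common endpoint $x_0=x(\xi_0)$. Let $y_0$ be the value of (8.3) at $\xi_0$. We claim that the images of the half-disk $\mathbb H\cap\{|w-x_0|<1/2\}$ under $G_{T^-}$ and $G_{T^+}$ are disjoint.

Suppose that $G_{T^-}(w)=G_{T^+}(w')$ for two points of this half-disk. Then $w=w'$, and the two lifts coincide. The resulting map is univalent on a punctured neighborhood of $x_0$, and it extends conformally across $x_0$. Consequently $P^q$ maps all points of $\Omega$ near $\Pi(y_0)$ into $\Omega$.

But $\Pi(y_0)$ is a critical point of $P^q$, and $P^q$ is injective on $\overline\Delta$. So points of $\Delta$ near the critical value have preimages in $\Omega$ near $\Pi(y_0)$. This contradiction proves the claim.

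**The ends of a gap.** Put $L=\min(|T^-|,|T^+|)$. Let $d$ be the larger value of $m$ on the two intervals of level $n$ adjacent to $\xi_0$. We show that
$$L\le Cd. \tag{8.4}$$
We may assume that $\Lambda:=\log(L/2d)>0$. Put $g^\pm(w)=G_{T^\pm}(x_0+w)-y_0$. By (8.2),
$$|g^\pm(\pm s)|\asymp s\qquad(d\le s\le L/2).$$

The map $g^+$ sends $(\mathbb C\setminus\mathbb R)\cup(0,L)$ into $\mathbb C\setminus(-\infty,0]$. For $s\le L/2$ and $|\vartheta|\le3\pi/4$, the points $s$ and $se^{i\vartheta}$ are at bounded hyperbolic distance in the first domain. By the Schwarz–Pick lemma, $|g^+(w)|\asymp|w|$ on
$$S^+=\{d<|w|<L/2,\ -3\pi/4<\arg w<0\}.$$
Likewise $|g^-(w)|\asymp|w|$ on the mirror image $S^-$ of $S^+$ in the imaginary axis.

Now use the metric $|dw|/|w|$. Each radial segment of $S^\pm$ has length $\Lambda$, and its image has length at least $\Lambda-C$. If $\Lambda>C$, the Cauchy–Schwarz inequality shows that each $g^\pm(S^\pm)$ has area at least $\frac{3\pi}4(\Lambda-C)^2/\Lambda$.

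The two images are disjoint, and both lie in a half-annulus of area $\pi(\Lambda+C)$. Thus
$$\frac{3\pi}{2}\,\frac{(\Lambda-C)^2}{\Lambda}\le\pi(\Lambda+C).$$
This bounds $\Lambda$ and proves (8.4).

**The middle of a gap.** For $y\in\overline T$, put $\delta(y)=|G_T(y)-y|$, using (8.3) at the endpoints. For every interval $I$ of level $n$, the number $m(I)$ is a value of $\delta$ on the closure of some gap. So it suffices to prove that
$$\epsilon:=\min_{\overline T}\delta\ \ge\ |T|/(Ca_{n+1}^2). \tag{8.5}$$

By (8.1) and (8.4), we have $\delta\ge|T|/C$ within distance $|T|/C$ of either end of $T$. Hence either $\epsilon\ge|T|/C$, and we are done, or the minimum is attained at a point $y_*$ at distance at least $|T|/C$ from the ends.

In the second case $G_T'(y_*)=1$. The Koebe distortion theorem gives
$$\delta(y)\le\epsilon+C(y-y_*)^2/|T|\qquad\text{for }|y-y_*|\le|T|/C,$$
after enlarging $C$. So $\delta\le C\epsilon$ on an interval $T'\subset T$ of length at least $\sqrt{\epsilon|T|}/C$.

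Iterate $G_T$, starting at the endpoint of $T'$ from which the orbit moves inward. While the orbit is in $T'$, each step has size at most $C\epsilon$. In the coordinate $\xi$, each step has size $\ell_n$, and $T$ has length at most $(a_{n+1}+2)\ell_n$. The orbit therefore crosses $T'$ in at most $a_{n+1}+3$ steps, and
$$\sqrt{\epsilon|T|}\le Ca_{n+1}\epsilon.$$
This is (8.5). Since $|T|\ge m_{n-1}$, Lemma E follows. ∎

## 9. Proofs of Corollary 1.2 and Theorems 1.3, 1.4 and 1.5

**Proof of Corollary 1.2.** By Theorem 2.3, $J(P_{\hat\lambda})$ is locally connected. For $p\ge2$, local connectivity passes from this straightened renormalization to $J(f_{\hat c})$ by Schleicher's theorem on fibers and renormalization [Sc]. Now apply Theorem 1.1. ∎

**Proof of Theorem 1.3.** Proposition 3.1 shows that (3) implies (1). If (1) holds, the proof of the main theorem shows that $J(f_{\hat c})$ is locally connected and that $\gamma_{c_k}\to\gamma_{\hat c}$ uniformly. This gives (2).

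Assume (2). By upper semicontinuity, it remains to prove that $\liminf r(\lambda_k)\ge r(\hat\lambda)$. We may pass to a subsequence as in Proposition 2.4.

Let $V_\rho=\hat\psi(\mathbb D_\rho)$ for $\rho<1$. For large $k$, the set $\chi_k(\overline{V_\rho})$ lies in a fixed compact subset of $U$, so it misses $J(f_{c_k})$. Thus $\overline{V_\rho}$ misses $J(P_{\lambda_k})$. Being connected and containing $0$, it lies in the basin of $0$.

Any locally uniform limit on $\Delta_{\hat\lambda}$ of iterates $P_{\lambda_k}^{n_k}$ fixes $0$ and takes values in $K(P_{\hat\lambda})$. By the open mapping theorem, it maps $\Delta_{\hat\lambda}$ into itself. By the Schwarz lemma, it maps $\overline{V_\rho}$ into itself. So, given $\rho<\rho'<1$, we have
$$P_{\lambda_k}^n(V_\rho)\subset V_{\rho'}\qquad\text{for all }n\ge0\text{ and all large }k.$$

For large $k$, the map $P_{\lambda_k}$ is injective on $V_{\rho'}$. Hence $\kappa_{\lambda_k}$ is univalent on $V_\rho$. Every limit of $\kappa_{\lambda_k}\circ\hat\psi$ on $\mathbb D_\rho$ commutes with the irrational rotation, so it equals $\zeta\mapsto\hat\psi'(0)\zeta$. It follows that $\kappa_{\lambda_k}(V_\rho)\supset\mathbb D_R$ for any $R<\rho\,r(\hat\lambda)$ and all large $k$.

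If $r(\lambda_k)<R$, then (2.2) would put $\omega_{\lambda_k}$ in $V_\rho$, which is impossible. Thus $r(\lambda_k)\ge R$, and (3) follows. ∎

**Proof of Theorem 1.4.** If $r(\hat\lambda)=0$, the limit is $0$ by Theorem 2.1. Otherwise, Theorem 2.1 and Lemma A show that $u(\lambda)=\psi_\lambda'(0)\to\hat\psi'(0)$ as $\lambda\to\hat\lambda$ non-tangentially. ∎

**Proof of Theorem 1.5.** For a rational $\vartheta\in(0,1)$, let $t^-(\vartheta)<t^+(\vartheta)$ be the characteristic angles of the cycle of angle doubling with rotation number $\vartheta$. There is an increasing function $t(\theta)$, defined and continuous on the irrationals, such that $t(\theta)\to t^\pm(\vartheta)$ as $\theta\to\vartheta^\pm$ [BS].

The angles $t^+/2$ and $(t^-+1)/2$ belong to the cycle. At the parameter $\Phi(e(\vartheta))$, the rays of the cycle land at the parabolic fixed point $e(\vartheta)/2$. Hence the ray of angle $t^\pm/2$ lands at $\pm e(\vartheta)/2$.

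Let $O_n^\pm$ be the set of irrational $\theta$ for which some $\rho\in(1-1/n,1)$ satisfies
$$\big|\gamma_{\Phi(\rho e(\theta))}(t(\theta)/2)\mp e(\theta)/2\big|<1/n.$$
This set is open in the irrationals, because $\gamma_c(t)$ is jointly continuous on $\mathbb X\times\mathbb R/\mathbb Z$. By the rational case of Theorem 1.1, it contains all irrationals sufficiently close to $\vartheta$ on the corresponding side. So it is also dense.

Take $\theta$ in the intersection of all the sets $O_n^\pm$, and put $z=\gamma_\sigma(t(\theta)/2)$. Along the internal ray of angle $\theta$, the point $h_c(z)$ accumulates at both $e(\theta)/2$ and $-e(\theta)/2$. ∎
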